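\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dy}{\,\mathrm{d}y}
\newcommand{\dhh}{\,\mathrm{d}h}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\bary}{bar}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1. }}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}

\title[Subelliptic harmonic maps into CAT(0) spaces]{Lipschitz regularity for subelliptic harmonic maps into CAT(0) spaces}
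\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that maps into a complete CAT(0) space which minimize the horizontal Dirichlet energy of a system of H\"ormander vector fields are locally Lipschitz. The step is arbitrary and no group structure is needed. The bound holds for the Euclidean distance of the domain, and its constant is independent of the target.

As applications we obtain sharp-order gradient estimates and Liouville theorems on all Carnot groups, and Lipschitz regularity of segregated minimizers for sub-Laplacians.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the interior regularity of harmonic maps from a sub-Riemannian domain into a metric space of nonpositive curvature. Given vector fields $X_1,\dots,X_m$ on an open set $\Omega\subset\R^n$, we study local minimizers $u\colon\Omega\to Y$ of
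\begin{equation}\label{eq:energy}
E(u,U):=\sum_{i=1}^m\int_U|X_iu|^2\dx,\qquad U\Subset\Omega .
\end{equation}
Here $|X_iu|$ is the metric speed of $u$ along the integral curves of $X_i$, that is, the directional energy density of Korevaar and Schoen. It is recalled in Section~\ref{sec:spaces}. Our hypotheses are as follows.

\begin{assumption}\label{ass}
The vector fields $X_1,\dots,X_m$ are smooth, and together with their iterated brackets they span $\R^n$ at every point of $\Omega$. The target $(Y,d)$ is a complete {\rm CAT(0)} space.
\end{assumption}

Under Assumption~\ref{ass} we show that, for $x,y$ in a ball $B$ with $2B\Subset\Omega$,
\begin{equation}\label{eq:intro}
d(u(x),u(y))\leq C\,E(u,2B)^{\frac12}\,|x-y|,
\end{equation}
with $C$ independent of $u$ and of $Y$; see Theorem~\ref{thm:main}.

For Riemannian domains, \eqref{eq:intro} is due to Gromov and Schoen \cite{GS} and to Korevaar and Schoen \cite{KS}. It is the starting point for the use of harmonic maps in rigidity theory. Jost \cite{Jos} proved H\"older continuity for much more general domains. The step from H\"older to Lipschitz continuity was made by Zhang and Zhu \cite{ZZ} for Alexandrov spaces, and by Gigli \cite{Gig} and Mondino and Semola \cite{MS} for ${\rm RCD}(K,N)$ spaces. These three works rely on a lower curvature bound for the domain. Genuinely sub-Riemannian manifolds satisfy no such bound \cite{RS}.

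Subelliptic harmonic maps into smooth manifolds were introduced by Jost and Xu \cite{JX}; see \cite{Dong} for Bochner formulas and existence results. For CAT(0) targets, Gui, Jost and Li-Jost \cite{GJL} proved H\"older continuity. The closest earlier result is that of Assimos, Gui and Jost \cite{AGJ}, who treat Lipschitz continuity for the Carnot--Carath\'eodory distance when the domain is a Heisenberg group. To the best of our knowledge, Lipschitz regularity for general H\"ormander systems has remained open, even for Carnot groups of step three.

\smallskip

Let us explain the obstruction and the way around it. If brackets of length $s$ are needed, the energy controls the increments $d(u(x+h),u(x))$ in $L^2$ only to order $|h|^{1/s}$. For $Y=\R$ one recovers the missing derivatives by differentiating the equation. In a metric target there is no equation to differentiate.

A similar lack of linearization is faced by Koch and Sch\"affner \cite{KoS}, who study quasilinear equations without strong monotonicity. They compare a solution with its translates, use nothing but monotonicity on the difference, and move the remaining difference quotient onto the test function. This controls second differences, and a Moser iteration in the spirit of \cite{Dom,BLS} turns that control into gradient bounds. We follow this plan. Since the difference $u(x+h)-u(x)$ has no meaning in $Y$, we work with the scalar kernel
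\[
K(x,y):=d^2(u(x),u(y)).
\]
The role of monotonicity is taken by Reshetnyak's quadruple inequality, read as a Cauchy--Schwarz inequality as in \cite{BN}. It bounds the \emph{mixed} second derivatives of $K$. Moving all other derivatives onto the test function gives a Caccioppoli inequality for a nonnegative quantity $\mathcal R(X_i)$. For $Y=\R$ this quantity equals $|X_iu(x)-X_iu(y)|^2$.

The main new point is how brackets are recovered from $\mathcal R$. For a smooth target, the Koszul formula expresses $\langle\nabla_WXu,Au\rangle$ through the pull-back metric alone, with no curvature term. We show that the same expression is the limit of the antisymmetric mixed derivative of $K$, and that it is controlled by $\mathcal R(X)$ in every CAT(0) space. The choice $W=[X,A]$ gives, up to cut-off functions,
\begin{equation}\label{eq:introbracket}
\big\||[X_i,A]u|\big\|_{L^2}^2\lesssim \|\nabla u\|_{L^\infty}\Big(\big\||Au|\big\|_{L^2}+\big\||X_iu|\big\|_{L^2}\Big)
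\end{equation}
for every smooth vector field $A$. The full gradient enters the right-hand side only to the first power. It can therefore be absorbed after finitely many brackets.

Several other ingredients have a history. Comparison with translates is the basis of the Lipschitz estimate in \cite{KS}, and two-point functions of this kind are central in \cite{ZZ}. A Bochner inequality for CAT(0) targets on Riemannian domains is proved in \cite{Fre}. The induction over brackets, with an exponent that halves at each step, is reminiscent of Kohn's proof \cite{Kohn} of H\"ormander's theorem \cite{Hor}. Riemannian approximation is a common device for subelliptic equations; see e.g.\ \cite{CM}.

\subsection{Main results}

We write $\lip u(x):=\limsup_{y\to x}d(u(x),u(y))/|x-y|$, where $|\cdot|$ is the Euclidean norm.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold and let $u\in W^{1,2}_{X,\loc}(\Omega,Y)$ be a local minimizer of \eqref{eq:energy}. Then $u$ has a representative that is locally Lipschitz for the Euclidean distance. Moreover, for open sets $U\Subset U'\Subset\Omega$ there is a constant $C$, depending only on $U$, $U'$ and the vector fields, such that
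\begin{equation}\label{eq:main}
\sup_U\,(\lip u)^2\leq C\,E(u,U')\qquad\text{and}\qquad \sup_U\,(\lip u)^2\leq C\inf_{P\in Y}\int_{U'}d^2(u,P)\dx .
\end{equation}
\end{theorem}

The Euclidean distance is locally bounded by a multiple of the Carnot--Carath\'eodory distance, so $u$ is also Lipschitz for the latter. The theorem says more: the derivatives in the bracket directions, which do not appear in the energy, are bounded as well. The target need not be locally compact or finite dimensional, and no lower bound on its curvature is assumed.

\begin{remark}
The statement is local, so it applies on any sub-Riemannian manifold with a smooth positive measure. The structure need not be equiregular. A density $\varrho$ in \eqref{eq:energy} is absorbed by replacing $X_i$ with $\sqrt\varrho\,X_i$. Boundary regularity is not addressed here.
\end{remark}

On Carnot groups the dilations turn \eqref{eq:main} into a scale invariant estimate for each layer. The case $k=1$ of the next result is a sub-Riemannian counterpart of Cheng's Liouville theorem \cite{Che}.

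\begin{corollary}\label{cor:carnot}
Let $\mathbb G$ be a Carnot group with Lie algebra $V_1\oplus\dots\oplus V_s$, and let $X_1,\dots,X_m$ be a basis of $V_1$. Denote Carnot--Carath\'eodory balls by $\mathcal B_R(x)$. For each left-invariant field $A\in V_k$ there is $C=C(\mathbb G,X_1,\dots,X_m,A)$ with the following property. Every local minimizer $u$ on $\mathcal B_R(x)$ with values in a complete {\rm CAT(0)} space satisfies
\begin{equation}\label{eq:carnot}
\big\||Au|\big\|_{L^\infty(\mathcal B_{R/2}(x))}\leq \frac{C}{R^k}\inf_{P\in Y}\Big(\fint_{\mathcal B_R(x)}d^2(u,P)\dy\Big)^{\frac12}.
\end{equation}
If $u$ is a local minimizer on $\mathbb G$ and $\sup_{\mathcal B_R(0)}d(u,u(0))=o(R^k)$ as $R\to\infty$, then $u$ is invariant under $\exp(V_k\oplus\dots\oplus V_s)$. In particular, entire minimizers of sublinear growth are constant.
\end{corollary}

Our second application is to segregated states, which are harmonic maps into a tree. In the Euclidean case their Lipschitz continuity is classical \cite{CTV,CL} and is obtained from monotonicity formulas. The natural analogue of the Alt--Caffarelli--Friedman formula fails already in the first Heisenberg group \cite{FF}.

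\begin{corollary}\label{cor:seg}
Let $X_1,\dots,X_m$ be as in Assumption~\ref{ass}. Suppose that $(u_1,\dots,u_N)$ locally minimizes $\sum_{i,j}\int|X_iu_j|^2\dx$ among $N$-tuples of nonnegative functions in $W^{1,2}_{X,\loc}(\Omega,\R)$ with $u_ju_l=0$ for $j\neq l$. Then each $u_j$ is locally Lipschitz for the Euclidean distance, with a bound as in \eqref{eq:main} whose constant is independent of $N$.
\end{corollary}

The positive and negative parts of a horizontal coordinate on a Carnot group form such a minimizer with $N=2$. So Lipschitz continuity cannot be improved to $C^1$ regularity.

Section~\ref{sec:prelim} collects known facts. The two-point estimates are proved in Section~\ref{sec:twopoint}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:lip}, and the corollaries in Section~\ref{sec:cor}.

\section{Notation and preliminary results}\label{sec:prelim}

Balls $B_r(x)$ are Euclidean, and $\lambda B$ is the ball concentric with $B$ of $\lambda$ times its radius. We identify vector fields with first order operators, so that $[A,W]=DW\,A-DA\,W$. For real-valued $\varphi$ we set $|X\varphi|^2:=\sum_i|X_i\varphi|^2$. We fix a radial function $0\leq\rho\in C_c^\infty(B_1(0))$ with $\int\rho=1$. We put $\rho_\delta:=\delta^{-n}\rho(\cdot/\delta)$ and define $\kappa>0$ by
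\begin{equation}\label{eq:kappa}
\int h_\alpha h_\beta\,\rho(h)\dhh=\kappa\,\delta_{\alpha\beta}.
\end{equation}

\subsection{CAT(0) spaces}

For $p,q\in Y$ and $\lambda\in[0,1]$, let $[p,q]_\lambda$ be the point on the geodesic from $p$ to $q$ at distance $\lambda d(p,q)$ from $p$.

\begin{lemma}\label{L:cat}
Let $Y$ be a complete {\rm CAT(0)} space. For $p,q,p',q',P\in Y$ and $\lambda,\lambda'\in[0,1]$,
\begin{gather}
\big|d^2(p,q')+d^2(q,p')-d^2(p,p')-d^2(q,q')\big|\leq 2\,d(p,q)\,d(p',q'),\label{eq:quad}\\
d([p,q]_\lambda,[p',q']_{\lambda'})\leq(1-\lambda)d(p,p')+\lambda d(q,q')+|\lambda-\lambda'|\,d(p',q'),\label{eq:convex}\\
d^2([p,q]_{\frac12},[p',q']_{\frac12})\leq\tfrac12d^2(p,p')+\tfrac12d^2(q,q')-\tfrac14\big(d(p,q)-d(p',q')\big)^2,\label{eq:mid}\\
d^2([P,p]_\lambda,[P,p']_{\lambda'})\leq\lambda\lambda'd^2(p,p')+(\lambda-\lambda')\big(\lambda d^2(P,p)-\lambda'd^2(P,p')\big).\label{eq:cone}
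\end{gather}
Every probability measure $\mu$ on $Y$ with separable support and finite first moment has a barycenter $\bary\mu$. The barycenter of a Dirac mass is its atom, and for every coupling $\pi$ of $\mu$ and $\nu$,
\begin{equation}\label{eq:bar}
d(\bary\mu,\bary\nu)\leq\int d(p,q)\,\mathrm d\pi(p,q).
\end{equation}
\end{lemma}

For \eqref{eq:quad}--\eqref{eq:mid} see \cite[Sections 2.1 and 2.2]{KS} or \cite[Section 2]{Stu}. For \eqref{eq:bar} see \cite[Theorem 6.3]{Stu}. The right-hand side of \eqref{eq:cone} is the corresponding squared distance in the Euclidean comparison triangle of $P,p,p'$.

\subsection{Function spaces}\label{sec:spaces}

The space $L^2_\loc(\Omega,Y)$ consists of the Borel maps $u$ with separable range such that $d(u,P)\in L^2_\loc(\Omega)$ for $P\in Y$. Let $A$ be a smooth vector field with local flow $\Phi_t$. For $t>0$ put
\[
D^A_tu(x):=t^{-1}d\big(u(\Phi_t(x)),u(x)\big).
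\]

\begin{lemma}\label{L:dir}
Suppose that $\liminf_{t\downarrow0}\|D_t^Au\|_{L^2(U)}<\infty$ for every $U\Subset\Omega$. Then $D^A_tu$ converges in $L^2_\loc(\Omega)$ as $t\downarrow0$. The limit is denoted by $|Au|$.
\end{lemma}

This is standard, see \cite{KS,GT}; a proof is given in Appendix~\ref{sec:app}. For $Y=\R$ the limit is the absolute value of the weak derivative $Au$.

We write $u\in W^{1,2}_{X,\loc}(\Omega,Y)$ if the hypothesis of Lemma~\ref{L:dir} holds for $A=X_1,\dots,X_m$. Such a map is a \emph{local minimizer} if $E(u,U)\leq E(w,U)$ whenever $U\Subset\Omega$ is open and $w\in W^{1,2}_{X,\loc}(\Omega,Y)$ agrees with $u$ outside a compact subset of $U$.

Maps into $Y$ can be mollified with barycenters. The next statement is the metric form of Friedrichs' lemma. It is also proved in Appendix~\ref{sec:app}.

\begin{lemma}\label{L:moll}
Let $u\in W^{1,2}_{X,\loc}(\Omega,Y)$ and $U\Subset\Omega$. For small $\delta>0$ let $u^\delta(x)$ be the barycenter of the push-forward of $\rho_\delta(y-x)\dy$ under $u$. Then $u^\delta$ is Lipschitz on $U$, and as $\delta\downarrow0$,
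\[
d(u^\delta,u)\to0\quad\text{and}\quad\big(|X_iu^\delta|-|X_iu|\big)_+\to0\qquad\text{in }L^2(U).
\]
\end{lemma}

H\"ormander's subelliptic estimate \cite{Hor,Kohn} bounds a fractional Sobolev norm of $\varphi\in C_c^\infty(U)$ by $\|X\varphi\|_{L^2}+\|\varphi\|_{L^2}$. Hence for every $U\Subset\Omega$ there are $\chi>1$ and $C<\infty$ with
\begin{equation}\label{eq:sobolev}
\|\varphi\|_{L^{2\chi}}\leq C\big(\|X\varphi\|_{L^2}+\|\varphi\|_{L^2}\big).
\end{equation}
By Lemma~\ref{L:moll}, this extends to all $\varphi\in W^{1,2}_{X,\loc}(\Omega,\R)$ with compact support in $U$. If the support has sufficiently small measure, H\"older's inequality gives in addition
\begin{equation}\label{eq:poincare}
\|\varphi\|_{L^2}\leq C\|X\varphi\|_{L^2}.
\end{equation}

\subsection{Lipschitz maps and the Riemannian problem}

Let $v\colon\Omega\to Y$ be locally Lipschitz. By Kirchheim's theorem \cite{Kir}, for a.e.\ $x$ there is a seminorm $\|\cdot\|_x$ on $\R^n$ with
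\[
d(v(x+h),v(x+h'))=\|h-h'\|_x+o(|h|+|h'|).
\]
Inequality \eqref{eq:quad} yields $\|a+b\|_x^2+\|a-b\|_x^2\leq2\|a\|_x^2+2\|b\|_x^2$. Replacing $(a,b)$ with $(a+b,a-b)$ gives the reverse inequality. Thus there is a positive semidefinite symmetric form $g_x$, measurable and locally bounded in $x$, such that
\begin{equation}\label{eq:metricdiff}
d^2(v(x),v(x+h))=g_x(h,h)+o(|h|^2)\qquad\text{for a.e. }x.
\end{equation}
We call $g$ the \emph{pull-back metric} of $v$, and we write $f:=\tr g$ for its Euclidean trace. For smooth vector fields $A,W$ we have, almost everywhere,
\begin{equation}\label{eq:gbasic}
|Av|^2=g(A,A),\qquad |g(A,W)|\leq|Av|\,|W|\sqrt f .
\end{equation}
Since $|\nabla d(v,P)|\leq\sqrt f$ for all $P$, the Lipschitz constant of $v$ on a ball is at most the $L^\infty$ norm of $\sqrt f$ on that ball.

Let $Z=(Z_1,\dots,Z_M)$ be a family of smooth vector fields. We call a locally Lipschitz map $v$ a \emph{Lipschitz minimizer for $Z$} if it minimizes $\sum_i\int|Z_iv|^2\dx$ with respect to locally Lipschitz, compactly supported perturbations.

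The following result is used only qualitatively. It combines Theorems 2.2 and 2.4.6 of \cite{KS} with the trace theory in Section 1.12 of that paper.

\begin{theorem}[Korevaar--Schoen]\label{thm:KS}
Let $B\subset\R^n$ be a ball and $\gamma$ a smooth Riemannian metric near $\overline B$. Let $\varphi$ be a Lipschitz map from a neighborhood of $\overline B$ into a complete {\rm CAT(0)} space $Y$. Then the Dirichlet energy of $\gamma$ has a minimizer $v$ among the maps in $W^{1,2}(B,Y)$ with the trace of $\varphi$. This minimizer is locally Lipschitz in $B$, and its extension by $\varphi$ is of class $W^{1,2}$ near $\overline B$.
\end{theorem}

For locally Lipschitz maps the energy in question is, up to normalization, $\int\gamma^{\alpha\beta}g_{\alpha\beta}\sqrt{\det\gamma}\dx$. Maps of class $W^{1,2}$ satisfy the hypothesis of Lemma~\ref{L:dir} for every smooth vector field, see \cite[Sections 1.8 and 1.9]{KS}.

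\section{Two-point estimates for Lipschitz minimizers}\label{sec:twopoint}

In this section $Z_1,\dots,Z_M$ are arbitrary smooth vector fields; no bracket condition is used. We set
\[
Z_0:=\sum_{i=1}^M(\dv Z_i)Z_i,\qquad L:=\sum_{i=1}^MZ_i^2+Z_0,
\]
so that $\int\psi\,L\varphi\dx=-\sum_{i=1}^M\int Z_i\psi\,Z_i\varphi\dx$ for compactly supported $\varphi$. For smooth vector fields $X,A,W$, where $W$ has compact support, define
\begin{equation}\label{eq:Gamma}
\begin{aligned}
\Gamma(X,A,W):=\int\Big(&g([X,A],W)+g(X,A)\dv W\\
&+g\big(A,[X,W]+W\dv X\big)-g\big(X,[A,W]+W\dv A\big)\Big)\dx .
\end{aligned}
\end{equation}
For a smooth map $v$ into a Riemannian manifold, the Koszul formula gives $\Gamma=-2\int\langle\nabla_WXv,Av\rangle\dx$. The definition \eqref{eq:Gamma} involves no derivative of $g$.

\begin{proposition}\label{P:twopoint}
Let $B$ be a ball with $\sum_{i=1}^M\|Z_i\|_{C^2(B)}\leq\Lambda$. Let $v\colon B\to Y$ be a Lipschitz minimizer for $Z$, with pull-back metric $g$ and $f=\tr g$. There are $c=c(n,M,\Lambda)$ and measurable functions $\beta_0,\dots,\beta_M$ with $|\beta_i|\leq cf$ such that the following holds for every nonnegative $\varphi\in C_c^\infty(B)$.
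\begin{enumerate}
\item[(i)] Subsolution property:
\begin{equation}\label{eq:H}
H(\varphi):=\int_B\Big(fL\varphi+\sum_{i=1}^M\beta_iZ_i\varphi+\beta_0\varphi\Big)\dx\geq0 .
\end{equation}
\item[(ii)] Commutator estimate: let $X\in\{Z_1,\dots,Z_M\}$, let $A,W$ be smooth vector fields, and suppose that $W$ has compact support and $\varphi\geq1$ on $\supp W$. Then
\begin{equation}\label{eq:comm}
\Gamma(X,A,W)^2\leq c\,H(\varphi)\int_B|W|^2\,|Av|^2\dx .
\end{equation}
\end{enumerate}
\end{proposition}

Minimality enters only through the next inequality, which for Riemannian domains goes back to \cite{GS}.

\begin{lemma}\label{L:target}
If $v$ is a Lipschitz minimizer for $Z$ on an open set and $P\in Y$, then in the sense of distributions
\begin{equation}\label{eq:target}
L\,d^2(v,P)\geq2\sum_{i=1}^M|Z_iv|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $0\leq\varphi\in C_c^\infty$. For small $t>0$ put $\lambda:=1-t\varphi$ and $v_t:=[P,v]_\lambda$. By \eqref{eq:convex}, $v_t$ is an admissible competitor. Apply \eqref{eq:cone} at the points $x$ and $x+\tau Z_i(x)$, divide by $\tau^2$ and let $\tau\downarrow0$. This gives, almost everywhere,
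\[
|Z_iv_t|^2\leq\lambda^2|Z_iv|^2+Z_i\lambda\;Z_i\big(\lambda d^2(v,P)\big)=|Z_iv|^2-t\Big(2\varphi|Z_iv|^2+Z_i\varphi\,Z_id^2(v,P)\Big)+O(t^2).
\]
Sum over $i$, integrate, use minimality and let $t\downarrow0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:twopoint}]
Set $K(x,y):=d^2(v(x),v(y))$ on $B\times B$. For a vector field $A$ we write $A^x$ and $A^y$ for its action in the first and second variable, and we put $\widetilde A:=A^x+A^y$. Derivatives of $K$ and $g$ are taken in the sense of distributions.

\step 1 Mixed second derivatives. Define the bilinear form
\[
b_{x,y}(\xi,\zeta):=-\tfrac12(\xi\cdot\nabla_x)(\zeta\cdot\nabla_y)K(x,y),\qquad\xi,\zeta\in\R^n.
\]
We claim that $b$ is locally bounded and that, for a.e.\ $(x,y)$ and all $\xi,\zeta$,
\begin{equation}\label{eq:CS}
|b_{x,y}(\xi,\zeta)|^2\leq g_x(\xi,\xi)\,g_y(\zeta,\zeta).
\end{equation}
Indeed, by \eqref{eq:quad},
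\begin{multline*}
\big|K(x+t\xi,y+t\zeta)-K(x+t\xi,y)-K(x,y+t\zeta)+K(x,y)\big|\\
\leq2\,d\big(v(x+t\xi),v(x)\big)\,d\big(v(y+t\zeta),v(y)\big).
\end{multline*}
Divide by $t^2$ and let $t\downarrow0$, using \eqref{eq:metricdiff} and dominated convergence. This proves \eqref{eq:CS} for rational $\xi,\zeta$, and hence for all $\xi,\zeta$.

By \eqref{eq:CS}, the symmetric form on $\R^n\times\R^n$ given by
\[
\mathcal G\big((\xi,\zeta),(\xi',\zeta')\big):=g_x(\xi,\xi')+g_y(\zeta,\zeta')+b_{x,y}(\xi,\zeta')+b_{x,y}(\xi',\zeta)
\]
is positive semidefinite. When vector fields are inserted into $g_x$ or $g_y$, they are evaluated at $x$ or $y$ respectively. Similarly, $b(X,A):=b_{x,y}(X(x),A(y))=-\frac12X^xA^yK$. Put
\begin{align*}
\mathcal R(X)&:=g_x(X,X)+g_y(X,X)-2b(X,X),\\
\mathcal S(X,A)&:=g_x(X,A)-g_y(X,A)+b(X,A)-b(A,X).
\end{align*}
With $\mathbf x:=(X(x),-X(y))$ and $\mathbf a:=(A(x),A(y))$ we have $\mathcal R(X)=\mathcal G(\mathbf x,\mathbf x)$ and $\mathcal S(X,A)=\mathcal G(\mathbf x,\mathbf a)$. The Cauchy--Schwarz inequality for $\mathcal G$ and \eqref{eq:CS} therefore give
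\begin{equation}\label{eq:RS}
\mathcal R(X)\geq0,\qquad\mathcal S(X,A)^2\leq2\,\mathcal R(X)\big(g_x(A,A)+g_y(A,A)\big).
\end{equation}

\step 2 Blow-up at the diagonal. For $\delta>0$ we use the coordinates $(x,h)$ defined by $y=x+\delta h$. In these coordinates
\[
\delta A^y=A(x+\delta h)\cdot\nabla_h,\qquad\widetilde A=A(x)\cdot\nabla_x+\frac{A(x+\delta h)-A(x)}{\delta}\cdot\nabla_h .
\]
As $\delta\downarrow0$, the coefficients of these two operators converge in $C^\infty_\loc(B\times\R^n)$. The limit operators are $A(x)\cdot\nabla_h$ and
\[
\widehat A:=A(x)\cdot\nabla_x+\big(DA(x)h\big)\cdot\nabla_h .
\]
By \eqref{eq:metricdiff} and dominated convergence, $\delta^{-2}K\to g_x(h,h)$ in $L^1_\loc(B\times\R^n)$. Consequently, in the sense of distributions on $B\times\R^n$,
\begin{equation}\label{eq:limits}
\begin{gathered}
\delta^{-2}\widetilde AK\to\widehat A\,[g_x(h,h)],\qquad\delta^{-2}\widetilde A^2K\to\widehat A^2[g_x(h,h)],\\
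\delta^{-1}A^yK\to2g_x(A,h),\qquad\delta^{-1}\widetilde XA^yK\to2\widehat X\,[g_x(A,h)].
\end{gathered}
\end{equation}

\step 3 A Caccioppoli inequality. We claim that there are functions $\beta_i$ as in the statement such that
\begin{equation}\label{eq:cacc}
\limsup_{\delta\downarrow0}\,\frac1{\delta^2}\iint\varphi(x)\rho(h)\sum_{i=1}^M\mathcal R(Z_i)(x,x+\delta h)\dhh\dx\leq\frac\kappa2\,H(\varphi).
\end{equation}
Since $\mathcal R\geq0$, this proves (i).

Apply Lemma~\ref{L:target} in the variable $x$ with $P=v(y)$, and in the variable $y$ with $P=v(x)$. Since $\widetilde Z_i^2=(Z_i^x)^2+(Z_i^y)^2+2Z_i^xZ_i^y$, we obtain
\[
\Big(\sum_{i=1}^M\widetilde Z_i^2+\widetilde Z_0\Big)K=L^xK+L^yK-4\sum_{i=1}^Mb(Z_i,Z_i)\geq2\sum_{i=1}^M\mathcal R(Z_i).
\]
Divide by $\delta^2$ and test with $\varphi(x)\rho(h)$. By \eqref{eq:limits}, twice the left-hand side of \eqref{eq:cacc} is at most
\begin{equation}\label{eq:adjoint}
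\iint g_x(h,h)\,\Big(\sum_{i=1}^M\widehat Z_i^2+\widehat Z_0\Big)^{*}(\varphi\rho)\dhh\dx .
\end{equation}
The formal adjoint of $\widehat A$ is $-\widehat A-2\dv A$, and $\widehat A\varphi=A\varphi$ because $\varphi$ does not depend on $h$. Moreover, $Z_0$ is a combination of $Z_1,\dots,Z_M$ with bounded coefficients. The product rule thus gives
\[
\Big(\sum_{i=1}^M\widehat Z_i^2+\widehat Z_0\Big)^{*}(\varphi\rho)=\rho\,L\varphi+\sum_{i=1}^Ma_i(x,h)\,Z_i\varphi+a_0(x,h)\,\varphi .
\]
The functions $a_i$ do not depend on $\varphi$, vanish for $|h|\geq1$, and are bounded in terms of $n,M,\Lambda$. Put $\beta_i(x):=\kappa^{-1}\int g_x(h,h)a_i(x,h)\dhh$. Then $|\beta_i|\leq cf$. By \eqref{eq:kappa}, the integral \eqref{eq:adjoint} equals $\kappa H(\varphi)$, and \eqref{eq:cacc} follows.

\step 4 The limit of $\mathcal S$. We claim that
\begin{equation}\label{eq:Slimit}
\lim_{\delta\downarrow0}\,\frac1\delta\iint\mathcal S(X,A)(x,x+\delta h)\;\rho(h)\,\big(h\cdot W(x)\big)\dhh\dx=\kappa\,\Gamma(X,A,W).
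\end{equation}
Substituting $X^x=\widetilde X-X^y$ and $A^x=\widetilde A-A^y$, we find
\[
b(X,A)-b(A,X)=-\tfrac12\big(X^xA^y-A^xX^y\big)K=-\tfrac12\big(\widetilde XA^y-\widetilde AX^y-[X,A]^y\big)K .
\]
Also, $\delta^{-1}(g_x(X,A)-g_y(X,A))\to-h\cdot\nabla_x[g(X,A)]$ in the sense of distributions. Together with \eqref{eq:limits}, this shows that
\begin{equation}\label{eq:Sigma}
\delta^{-1}\mathcal S(X,A)\to g([X,A],h)-h\cdot\nabla_x[g(X,A)]-\widehat X[g(A,h)]+\widehat A[g(X,h)].
\end{equation}
Each term on the right has the form $\sum_\alpha h_\alpha T_\alpha$, with distributions $T_\alpha$ on $B$. By \eqref{eq:kappa}, its pairing with $\rho(h)\,h\cdot W(x)$ is $\kappa\sum_\alpha\langle T_\alpha,W_\alpha\rangle$.

The first two terms of \eqref{eq:Sigma} produce the first two terms of \eqref{eq:Gamma}. For the third we write
\[
\widehat X[g(A,h)]=\sum_\alpha h_\alpha X[g(A,e_\alpha)]+g(A,DX\,h).
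\]
Its contribution to the limit is therefore $\kappa$ times
\[
\int\Big(\sum_\alpha g(A,e_\alpha)\big(XW_\alpha+W_\alpha\dv X\big)-g(A,DX\,W)\Big)\dx=\int g\big(A,[X,W]+W\dv X\big)\dx .
\]
The fourth term is the same with $X$ and $A$ exchanged and the opposite sign. This proves \eqref{eq:Slimit}.

\step 5 Conclusion. We use \eqref{eq:RS}, the Cauchy--Schwarz inequality, $|h|\leq1$ on $\supp\rho$, and $\varphi\geq1$ on $\supp W$. They show that the square of the expression under the limit in \eqref{eq:Slimit} is at most
\[
\Big(\frac1{\delta^2}\iint\varphi\rho\,\mathcal R(X)\dhh\dx\Big)\Big(2\iint\rho(h)|W(x)|^2\big(|Av|^2(x)+|Av|^2(x+\delta h)\big)\dhh\dx\Big).
\]
The first factor is controlled by \eqref{eq:cacc}. The second converges to $4\int|W|^2|Av|^2\dx$. This gives (ii).
\end{proof}

\section{Uniform Lipschitz estimates and proof of Theorem~\ref{thm:main}}\label{sec:lip}

For $\e\in(0,1]$ we consider the elliptic family
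\[
Z^\e:=(X_1,\dots,X_m,\e\partial_1,\dots,\e\partial_n).
\]
The main result of this section is a bound for its minimizers that does not depend on $\e$.

\begin{proposition}\label{P:apriori}
Let Assumption~\ref{ass} hold and let $B\Subset\Omega$ be a ball. There is a constant $C$, depending only on $B$ and $X_1,\dots,X_m$, such that the following holds for all $\e\in(0,1]$. If $v\colon B\to Y$ is a Lipschitz minimizer for $Z^\e$ with pull-back metric $g$, then
\begin{equation}\label{eq:apriori}
\|\tr g\|_{L^\infty(\frac12B)}\leq C\,E(v,B).
\end{equation}
\end{proposition}

We first show how the theorem follows, and prove the proposition afterwards.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n\geq3$. Otherwise we pass to $\Omega\times\R^2$, add the two new coordinate fields to the system, and extend $u$ independently of the new variables. By Lemma~\ref{L:dir} and Fubini's theorem, almost every slice of a competitor for the extension is a competitor for $u$. So the extension is again a local minimizer.

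Let $B$ be a ball with $4B\Subset U'$, so small that \eqref{eq:poincare} holds for functions supported in $2B$.

\step 1 Approximation. Let $u^\delta$ be as in Lemma~\ref{L:moll}. Since $u^\delta$ is Lipschitz, we can choose $\e=\e(\delta)\in(0,1]$ with $\e^2\sum_\alpha\int_B|\partial_\alpha u^\delta|^2\dx\leq\delta$. Put
\[
a:=\sum_{i=1}^mX_i\otimes X_i+\e^2I,\qquad\gamma:=(\det a)^{\frac1{n-2}}a^{-1}.
\]
Then $\gamma^{\alpha\beta}\sqrt{\det\gamma}=a^{\alpha\beta}$, so the Dirichlet energy of $\gamma$ is the energy of the family $Z^\e$. Theorem~\ref{thm:KS} provides a Lipschitz minimizer $v_\delta$ for $Z^\e$ in $B$ with the trace of $u^\delta$. We extend it by $u^\delta$ to $4B$. Comparison with $u^\delta$ gives $E(v_\delta,B)\leq E(u^\delta,B)+\delta$. Hence, by Lemma~\ref{L:moll},
\begin{equation}\label{eq:energybound}
\limsup_{\delta\downarrow0}E(v_\delta,2B)\leq E(u,2B).
\end{equation}

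\step 2 Convergence. We claim that $\psi_\delta:=d(u,v_\delta)\to0$ in $L^2(B)$.

Choose $\eta\in C_c^\infty(3B)$ with $0\leq\eta\leq1$ and $\eta=1$ on $2B$. Set $w:=[u,v_\delta]_{\eta/2}$, extended by $u$ outside $3B$. By \eqref{eq:convex}, $w$ belongs to $W^{1,2}_{X,\loc}(\Omega,Y)$, and on $4B\setminus2B$
\[
|X_iw|\leq\big(1-\tfrac\eta2\big)|X_iu|+\tfrac\eta2|X_iu^\delta|+\tfrac12|X_i\eta|\,d(u,u^\delta).
\]
Lemma~\ref{L:moll} then gives $E(w,4B\setminus2B)\leq E(u,4B\setminus2B)+o(1)$. On $2B$, inequality \eqref{eq:mid} yields
\[
|X_iw|^2\leq\tfrac12|X_iu|^2+\tfrac12|X_iv_\delta|^2-\tfrac14|X_i\psi_\delta|^2 .
\]
The minimality of $u$ and \eqref{eq:energybound} imply
\[
E(u,4B)\leq E(w,4B)\leq E(u,4B)-\frac14\int_{2B}|X\psi_\delta|^2\dx+o(1).
\]
Thus $X\psi_\delta\to0$ in $L^2(2B)$. Outside $B$ we have $\psi_\delta=d(u,u^\delta)$, which tends to zero in $L^2(2B\setminus B)$. If $\zeta\in C_c^\infty(2B)$ equals one on $B$, it follows that $X(\zeta\psi_\delta)\to0$ in $L^2$. The claim is now a consequence of \eqref{eq:poincare}.

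\step 3 Conclusion. By Proposition~\ref{P:apriori} and \eqref{eq:energybound}, the Lipschitz constant of $v_\delta$ on $\frac12B$ is at most $CE(u,2B)^{1/2}+o(1)$. A subsequence of $v_\delta$ converges to $u$ almost everywhere in $B$, and $Y$ is complete. So $u$ has a representative on $\frac12B$ with Lipschitz constant at most $CE(u,2B)^{1/2}$. Covering $\overline U$ by finitely many such half balls proves the first inequality in \eqref{eq:main}. As $U$ is arbitrary, $u$ is locally Lipschitz in $\Omega$.

In particular, Lemma~\ref{L:target} applies to $u$ with $Z=(X_1,\dots,X_m)$. Test \eqref{eq:target} with $\eta^2$, where $\eta\in C_c^\infty(U')$, and use $|X_id^2(u,P)|\leq2d(u,P)|X_iu|$. This gives
\[
\sum_{i=1}^m\int\eta^2|X_iu|^2\dx\leq4\int|X\eta|^2d^2(u,P)\dx .
\]
The second inequality in \eqref{eq:main} now follows from the first, applied with an intermediate set between $U$ and $U'$.
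\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:apriori}]
Here $\lesssim$ hides constants that depend only on $B$ and $X_1,\dots,X_m$. The $C^2$ norms of the fields in $Z^\e$ are bounded uniformly in $\e$, so the constant of Proposition~\ref{P:twopoint} is of this kind. We denote these fields by $Z_1,\dots,Z_M$.

Write $B=B_R$ and $f=\tr g$. All balls below are concentric with $B$, and $\frac R2\leq r<r'\leq\frac{3R}4$. The quantity
\[
S(r):=\|f\|_{L^\infty(B_r)}
\]
is finite because $v$ is locally Lipschitz.

\step 1 Brackets. For a multi-index $I=(i_1,\dots,i_k)$ with entries in $\{1,\dots,m\}$, let
\[
X_I:=[X_{i_1},[X_{i_2},\dots,[X_{i_{k-1}},X_{i_k}]\dots]]
\]
and $|I|:=k$. By Assumption~\ref{ass} and compactness, there is $s\in\mathbb N$ such that the fields $X_I$ with $|I|\leq s$ span $\R^n$ at every point of $\overline B$. With $\theta:=2^{1-s}$, we claim that
\begin{equation}\label{eq:L1}
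\int_{B_r}f\dx\lesssim(r'-r)^{-2}\,S(r')^{1-\theta}\,E(v,B)^\theta .
\end{equation}

Put $N_k(r):=\sum_{|I|\leq k}\int_{B_r}|X_Iv|^2\dx$ and $r'':=\frac12(r+r')$. Choose cut-off functions $\eta\in C_c^\infty(B_{r''})$ and $\varphi\in C_c^\infty(B_{r'})$ with values in $[0,1]$, such that $\eta=1$ on $B_r$ and $\varphi=1$ on $B_{r''}$. We may assume that their derivatives of order $j\leq2$ are $\lesssim(r'-r)^{-j}$. By the definition \eqref{eq:H},
\[
H(\varphi)\lesssim(r'-r)^{-2}S(r').
\]
Let $i\leq m$ and $|I|\leq k<s$. We apply \eqref{eq:comm} with $X=X_i$, $A=X_I$ and $W=\eta[X,A]$, and obtain
\[
|\Gamma(X,A,W)|\lesssim(r'-r)^{-1}S(r')^{\frac12}N_k(r')^{\frac12}.
\]
The first term in \eqref{eq:Gamma} equals $\int\eta\,|[X,A]v|^2\dx$. Each of the other three terms has $A$ or $X$ as an argument of $g$. By \eqref{eq:gbasic} they are bounded by a constant times
\[
(r'-r)^{-1}\int_{B_{r'}}\big(|Av|+|Xv|\big)\sqrt f\dx\lesssim(r'-r)^{-1}S(r')^{\frac12}N_k(r')^{\frac12}.
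\]
This is the estimate announced in \eqref{eq:introbracket}. We sum over $i$ and $I$, and use $N_k(r)\lesssim S(r')^{1/2}N_k(r')^{1/2}$ for the shorter brackets. The result is
\begin{equation}\label{eq:Nk}
N_{k+1}(r)\lesssim(r'-r)^{-1}S(r')^{\frac12}N_k(r')^{\frac12}.
\end{equation}
Applying \eqref{eq:Nk} $s-1$ times, on equally spaced radii between $r$ and $r'$, gives
\[
N_s(r)\lesssim(r'-r)^{-2}S(r')^{1-\theta}N_1(r')^\theta.
\]
Finally, $N_1(r')\leq E(v,B)$, and the spanning property gives $f\lesssim\sum_{|I|\leq s}|X_Iv|^2$. This proves \eqref{eq:L1}.

\step 2 Weak differentiability of $f$. We claim that $f\in W^{1,2}_\loc(B)$. No uniform bound is needed here.

Let $X\in\{Z_1,\dots,Z_M\}$ and $\psi\in C_c^\infty(B)$. For $A=e_\alpha$ and $W=\psi e_\alpha$, the two terms in \eqref{eq:Gamma} that contain $\partial_\alpha\psi$ cancel. Hence
\[
\sum_{\alpha=1}^n\Gamma(X,e_\alpha,\psi e_\alpha)=\int f\dv(\psi X)\dx+2\sum_{\alpha=1}^n\int\psi\,g([X,e_\alpha],e_\alpha)\dx .
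\]
Since $g$ is locally bounded, \eqref{eq:comm} shows that $|\int f\dv(\psi X)\dx|\leq C'\|\psi\|_{L^2}$ for all $\psi$ supported in a given compact set. The constant $C'$ depends on $v$ and on that set. Thus $Xf\in L^2_\loc(B)$. The claim follows because the fields $\e\partial_\alpha$ belong to $Z^\e$.

\step 3 Moser iteration. Let $\chi>1$ be the exponent in \eqref{eq:sobolev} for $U=B$. We claim that
\begin{equation}\label{eq:moser}
S(r)\lesssim(r'-r)^{-\frac\chi{\chi-1}}\|f\|_{L^2(B_{r'})}.
\end{equation}
By Step 2 and density, \eqref{eq:H} becomes
\[
\sum_{i=1}^M\int Z_if\,Z_i\varphi\dx\leq\int\Big(\sum_{i=1}^M\beta_iZ_i\varphi+\beta_0\varphi\Big)\dx
\]
for all nonnegative $\varphi\in W^{1,2}(B)$ with compact support. Take $\varphi=\eta^2f^{2\sigma-1}$, where $\sigma\geq1$ and $0\leq\eta\in C_c^\infty(B)$. This is admissible because $f$ is locally bounded. Using $|\beta_i|\lesssim f$ and Young's inequality, and dividing by $2\sigma-1$, we find
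\[
\sum_{i=1}^M\int\eta^2f^{2\sigma-2}|Z_if|^2\dx\lesssim\int\big(\eta^2+|\nabla\eta|^2\big)f^{2\sigma}\dx .
\]
We keep only the fields $X_1,\dots,X_m$ on the left and apply \eqref{eq:sobolev} to $\eta f^\sigma$. For a standard cut-off function $\eta$ between $B_r$ and $B_{r'}$ this gives
\[
\|f\|_{L^{2\sigma\chi}(B_r)}\leq\Big(\frac{C\sigma}{r'-r}\Big)^{\frac1\sigma}\|f\|_{L^{2\sigma}(B_{r'})},
\]
with $C\lesssim1$. Iterating with $\sigma_j=\chi^j$ on the radii $r+2^{-j}(r'-r)$, $j\geq0$, proves \eqref{eq:moser}.

\step 4 Absorption. We have $\|f\|_{L^2(B_{r''})}^2\leq S(r')\int_{B_{r''}}f\dx$. Use \eqref{eq:moser} between $r$ and $r''$, and \eqref{eq:L1} between $r''$ and $r'$. With $\nu:=1+\frac{\chi}{\chi-1}$, we obtain
\[
S(r)\lesssim(r'-r)^{-\nu}\,S(r')^{1-\frac\theta2}\,E(v,B)^{\frac\theta2}.
\]
By Young's inequality,
\[
S(r)\leq\tfrac12S(r')+C(r'-r)^{-\frac{2\nu}\theta}E(v,B)\qquad\text{for }\tfrac R2\leq r<r'\leq\tfrac{3R}4 .
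\]
The function $S$ is bounded on this interval. The standard iteration lemma \cite[Lemma 6.1]{Giu} therefore removes the first term on the right, which yields \eqref{eq:apriori}.
\end{proof}

\section{Proofs of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:carnot}]
We identify $\mathbb G$ with $\R^n$ by exponential coordinates, so that Lebesgue measure is a Haar measure. Let $\delta_R$ denote the dilations. The map $u_R(y):=u(x\cdot\delta_Ry)$ is a local minimizer on $\mathcal B_1(0)$. For $A\in V_k$ we have $|Au_R|(y)=R^k|Au|(x\cdot\delta_Ry)$. Apply the second inequality in \eqref{eq:main} to $u_R$ with $U=\mathcal B_{1/2}(0)$ and $U'=\mathcal B_{3/4}(0)$. Since $|Au_R|\leq|A|\lip u_R$, this gives \eqref{eq:carnot}.

Under the growth assumption we let $R\to\infty$ in \eqref{eq:carnot}. It follows that $|Au|=0$ almost everywhere for all $A\in V_j$ with $j\geq k$. As $u$ is locally Lipschitz, $u(y\cdot\exp(tA))=u(y)$ for all $y$ and $t$. The elements $\exp(tA)$ generate the subgroup $\exp(V_k\oplus\dots\oplus V_s)$.
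\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:seg}]
Let
\[
Y:=\{z\in[0,\infty)^N:z_jz_l=0\text{ for }j\neq l\},\qquad d(z,z'):=\sum_j|z_j-z'_j|.
\]
This is a complete metric tree, and hence a CAT(0) space. A map $w=(w_1,\dots,w_N)$ belongs to $W^{1,2}_{X,\loc}(\Omega,Y)$ if and only if its components belong to $W^{1,2}_{X,\loc}(\Omega,\R)$. In that case $|X_iw|=\sum_j|X_iw_j|$.

Since $X_iw_j=0$ almost everywhere on $\{w_j=0\}$, at most one summand is nonzero at almost every point. Thus $|X_iw|^2=\sum_j|X_iw_j|^2$. So $u=(u_1,\dots,u_N)$ is a local minimizer of \eqref{eq:energy}, and Theorem~\ref{thm:main} applies.
\end{proof}

\appendix
\section{Proofs of Lemma~\ref{L:dir} and Lemma~\ref{L:moll}}\label{sec:app}

We use that translations, and more generally flows of smooth vector fields, act continuously on $L^2_\loc(\Omega,Y)$. To see this, embed the separable range of $u$ isometrically into a Banach space.

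\begin{proof}[Proof of Lemma~\ref{L:dir}]
Fix an open set $U\Subset\Omega$, and let $G$ be a weak limit in $L^2(U)$ of $D^A_{t_j}u$ for some sequence $t_j\downarrow0$. We work on a compact subset of $U$ and take $t$ small. With $N_j:=\lfloor t/t_j\rfloor$, the triangle inequality gives
\[
d\big(u\circ\Phi_{N_jt_j},u\big)\leq t_j\sum_{l=0}^{N_j-1}\big(D^A_{t_j}u\big)\circ\Phi_{lt_j}.
\]
Test with a nonnegative continuous function, change variables in each summand, and let $j\to\infty$. This yields
\[
D_t^Au\leq G_t:=\fint_0^tG\circ\Phi_\tau\,\mathrm d\tau .
\]
We have $G_t\to G$ in $L^2_\loc(U)$. So $D^A_tu$ is bounded in $L^2_\loc(U)$, and every weak limit point $G'$ satisfies $G'\leq G$. Exchanging the roles of $G$ and $G'$ gives $G'=G$.

The nonnegative functions $G_t-D_t^Au$ therefore tend to zero weakly, and hence in $L^1_\loc(U)$. They are dominated by the $L^2_\loc$-convergent family $G_t$, so they tend to zero in $L^2_\loc(U)$ as well.
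\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:moll}]
For a bounded, compactly supported probability density $k$, write $\bary(u,k)$ for the barycenter of the push-forward of $k\dy$ under $u$. From \eqref{eq:bar} we get
\begin{equation}\label{eq:bar2}
\begin{aligned}
d\big(\bary(u,k),\bary(u',k)\big)&\leq\int d(u,u')\,k\dy,\\
d\big(\bary(u,k),\bary(u,k')\big)&\leq\int d(u,P)\,|k-k'|\dy\qquad\text{for all }P\in Y.
\end{aligned}
\end{equation}
For the second line, use a coupling that leaves the common mass $\min\{k,k'\}$ in place, and apply the triangle inequality through $P$ to the rest. The second line shows that $u^\delta$ is Lipschitz on $U$. Put
\[
\omega_\delta(x):=\fint_{B_{2\delta}(x)}d(u(y),u(x))\dy .
\]
Then $\omega_\delta\to0$ in $L^2(U)$, and the first line of \eqref{eq:bar2} gives $d(u^\delta,u)\leq C\omega_\delta$.

Let $\Phi_t$ be the flow of $X_i$ and fix $x\in U$. A change of variables shows that
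\[
u^\delta(\Phi_t(x))=\bary(u\circ\Phi_t,k_t),\qquad k_t(y):=\rho_\delta\big(\Phi_t(y)-\Phi_t(x)\big)\det D\Phi_t(y).
\]
For small $t$, the function $k_t$ is supported in $B_{2\delta}(x)$, and there $|X_i(\Phi_t(y))-X_i(\Phi_t(x))|\leq C\delta$. Hence $|\partial_tk_t|\leq C\delta^{-n}$, with $C$ independent of $\delta$. Both lines of \eqref{eq:bar2}, with $P=u(x)$, now give
\[
D_t^{X_i}u^\delta(x)\leq\int\big(D^{X_i}_tu\big)\,k_t\dy+C\omega_\delta(x).
\]
Letting $t\downarrow0$, we find $|X_iu^\delta|\leq\rho_\delta*|X_iu|+C\omega_\delta$ almost everywhere in $U$. The right-hand side converges to $|X_iu|$ in $L^2(U)$.
\end{proof}

\end{document}
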